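\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gG}{\mathfrak{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}
\title[Herglotz functions on non-rectangular lattices]{Gabor frames for Herglotz functions\\ on non-rectangular lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Belov, Kulikov and Lyubarskii proved that a Herglotz window generates a Gabor frame over every rectangular lattice of density at least one. We find all shapes of lattices for which this statement holds. It holds for rhombic lattices, including the hexagonal one, and fails for every shape that is neither rectangular nor rhombic. For shapes incommensurable with a rectangular one it fails at every rational density, however large. Above the critical density the positive result extends to irregular translations and to convolutions of totally positive functions with three times monotone functions.
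\end{abstract}
\maketitle

\section{Introduction and main results}

This paper is about Gabor systems whose window is a \emph{Herglotz function},
\begin{equation}\label{herg}
g(t)=\sum_{k=1}^N\frac{a_k}{t-iw_k},\qquad a_k>0,\ w_k>0 .
\end{equation}
By the main theorem of Belov, Kulikov and Lyubarskii \cite[Theorem 1.1]{BKL}, such a window generates a frame over $\alpha\Z\times\beta\Z$ whenever $\alpha\beta\le1$. We show that the product structure of the lattice is not needed. What is needed, and is also enough, is mirror symmetry.

\subsection{Gabor systems}
Let $\pi_{(x,y)}g(t)=e^{2\pi iyt}g(t-x)$. For $\Gamma\subset\R^2$ put $\gG(g;\Gamma)=\{\pi_\gamma g\}_{\gamma\in\Gamma}$. This system is a \emph{frame} if, for some $0<A\le B<\infty$,
$$A\|f\|^2\le\sum_{\gamma\in\Gamma}|\langle f,\pi_\gamma g\rangle|^2\le B\|f\|^2,\qquad f\in L^2(\R).$$
The density $D(\Gamma)$ of a lattice is the reciprocal of its covolume. A frame over a lattice requires $D(\Gamma)\ge1$. For this and other background see \cite{Gro}.

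\subsection{Frame set}
The Gaussian generates a frame over every lattice with $D(\Gamma)>1$ \cite{L,SW}. For other windows, attention has centred on rectangular lattices. There the answer is known for the one-sided exponential \cite{J}, for totally positive functions of finite and of Gaussian type \cite{GS,GRS} and, by a recent theorem, for all continuous integrable totally positive functions \cite{DGLST}.

Belov and Kulikov \cite{BK} extended the theorem on Herglotz functions to uniformly decreasing windows on a semi-axis, and to sets $\Lambda\times\beta\Z$. Irregular systems for a single Cauchy or Poisson kernel are studied in \cite{BKL2,BS}.

\subsection{Main results}
Call a lattice \emph{symmetric} if it is invariant under $(x,y)\mapsto(x,-y)$. A symmetric lattice has non-zero points on both axes. Any lattice with non-zero points on both axes has the form
\begin{equation}\label{shear}
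\Gamma=\{(\alpha j,\beta(n+\tau j)):\ j,n\in\Z\},\qquad \tau\in\mathbb{Q}\cap[0,1),
\end{equation}
and $D(\Gamma)=(\alpha\beta)^{-1}$. It is symmetric exactly when $\tau=0$ (\emph{rectangular} lattices) or $\tau=\frac12$ (\emph{rhombic} lattices). The choice $\tau=\frac12$, $\alpha=\frac{\sqrt3}2\beta$ gives the hexagonal lattice.

\begin{theorem}\label{main}
Let $g$ be a Herglotz function and let $\Gamma$ be a symmetric lattice. Then $\gG(g;\Gamma)$ is a frame if and only if $D(\Gamma)\ge1$.
\end{theorem}

The case $\tau=0$ is the theorem of \cite{BKL}. No further shape can be added.

\begin{theorem}\label{neg}
Let $\Gamma$ be a non-symmetric lattice.
\begin{enumerate}
\item[(i)] If $\Gamma$ has non-zero points on both axes and $D(\Gamma)=1$, then $\gG(\frac1{t-iw};\Gamma)$ is not a frame for some $w>0$.
\item[(ii)] If one of the axes contains no non-zero point of $\Gamma$ and $D(\Gamma)$ is rational, then $\gG(g;\Gamma)$ is not a frame for some Herglotz function $g$.
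\end{enumerate}
\end{theorem}

\begin{corollary}\label{class}
Let $\Gamma$ be a lattice of density one. Let $\Sigma$ be the set of $s>0$ such that $\gG(g;s\Gamma)$ is a frame for every Herglotz function $g$. Then
\begin{enumerate}
\item[(i)] $\Sigma=(0,1]$ if and only if $\Gamma$ is rectangular or rhombic;
\item[(ii)] $\Sigma$ contains all small $s>0$ if and only if $\Gamma$ has a rectangular sublattice.
\end{enumerate}
\end{corollary}

Both parts follow at once from the two theorems. For (ii), note that a lattice is a finite union of translates of any sublattice of rank two.

\subsection{Other windows and irregular translations}
We write $\hat g(\xi)=\int g(t)e^{-2\pi i\xi t}dt$. Let $\mathcal P$ be the set of probability measures $\psi$ with
\begin{equation}\label{pf}
\hat\psi(\xi)=e^{-\kappa\xi^2-2\pi i\nu\xi}\prod_j\frac{e^{2\pi i\nu_j\xi}}{1+2\pi i\nu_j\xi},\qquad \kappa\ge0,\quad \nu,\nu_j\in\R,\quad \sum\nu_j^2<\infty .
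\end{equation}
By Schoenberg's theorem \cite{Sch}, those which are not point masses are exactly the totally positive probability densities. These are bounded and decay exponentially.

Let $\mathcal M$ be the set of non-zero finite measures $\mu=b\delta_0+m(t)\,dt$, $b\ge0$, such that $m(t)$ and $m(-t)$ are \emph{three times monotone} on $(0,\infty)$. A function $f\ge0$ is three times monotone if it is $C^1$ and $-f'$ is non-negative, non-increasing and convex.

\begin{definition}
A window $g=\psi*\mu$, where $\psi\in\mathcal P$ and $\mu\in\mathcal M$, is \emph{admissible} in either of the following cases:
\begin{enumerate}
\item[(I)] $\psi=\delta_0$, $b=0$, and $g=m$ is bounded and has unbounded support;
\item[(II)] $\psi$ is not a point mass and $g$ is continuous.
\end{enumerate}
\end{definition}

\begin{theorem}\label{gen}
Let $g$ be admissible, $\beta>0$ and $\tau\in\{0,\frac12\}$. Suppose that
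$$0<\inf_{j\in\Z}(\lambda_{j+1}-\lambda_j)\le\sup_{j\in\Z}(\lambda_{j+1}-\lambda_j)<1/\beta .$$
Then $g$ generates a frame over $\{(\lambda_j,\beta(n+\tau j)):j,n\in\Z\}$.
\end{theorem}

\begin{corollary}\label{cont}
Let $g$ be a continuous admissible window or the Fourier transform of one, and let $\Gamma$ be a symmetric lattice. Then $\gG(g;\Gamma)$ is a frame if and only if $D(\Gamma)>1$.
\end{corollary}

Up to constant factors, Corollary \ref{cont} covers the following windows.
\begin{itemize}
\item Rational functions $h/p$, where $h$ is a Herglotz function and $p$ is a non-constant polynomial with zeros in $i\R\setminus\{0\}$.
\item Continuous integrable totally positive functions. For rectangular $\Gamma$ this case is the theorem of \cite{DGLST}, which we do not use.
\item Integrable bell-shaped functions, that is, smooth $g\ge0$ vanishing at infinity whose $n$-th derivative changes sign exactly $n$ times for every $n$. Kwa\'snicki and Simon \cite{KS} proved that these have the form $\psi*\mu$ with $m(\pm t)$ completely monotone.
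\end{itemize}

\subsection{Concluding remarks}

\subsubsection*{Monotone windows}
On rectangular lattices the theorem of \cite{BKL} is explained by monotonicity on the Fourier side \cite{BK}. On rhombic lattices monotonicity is not enough; see the end of Section \ref{pm}.

\subsubsection*{The method}
Our tool is the signed area of a polygon, viewed as a quadratic form in its support numbers. Its relation to Wirtinger's inequality is classical; see \cite{Iz}. Gr\"ochenig \cite{G92} used Wirtinger's inequality for irregular sampling, and Antony Selvan \cite{Sel} used it in shift-invariant spaces. Here the normals of the polygon are adapted to the window, and this is what lets us reach the critical density.

\subsubsection*{What remains open}
We classify shapes, not individual lattices. For non-symmetric $\Gamma$ we do not determine the whole set $\Sigma$, and we have no counterexamples of irrational density.

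\subsection{The structure of the paper}
Section \ref{crit} reduces the frame property to sampling inequalities. Section \ref{pos} contains the proofs of Theorems \ref{gen} and \ref{main} and of Corollary \ref{cont}. Theorem \ref{neg} is proved in Section \ref{cex}.

The notation $U\lesssim V$ stands for $U\le CV$, where $C$ depends only on the window and on the number $\eps$ introduced below. If also $V\lesssim U$, we write $U\asymp V$.

\section{Frame criterion}\label{crit}

\subsection{Preliminaries}
Up to constant factors and a rescaling of the $w_k$, the functions \eqref{herg} are the Fourier transforms of
\begin{equation}\label{phi}
\phi(t)=\sum_{k=1}^Na_ke^{-w_kt}\chi_{[0,\infty)}(t),\qquad a_k,w_k>0 .
\end{equation}
The Fourier transform rotates the time-frequency plane through a right angle. This preserves all our assumptions on lattices, so we may work with $\phi$ in Theorems \ref{main} and \ref{neg}. The window $\phi$ is admissible of type (I). We take all windows of type (I) to be right-continuous.

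The class of admissible windows is invariant under dilation and reflection. Each of them satisfies
\begin{equation}\label{wiener}
\sum_k\sup_{[k,k+1]}|g|<\infty,\qquad \hat g(\xi)\ne0\quad(\xi\in\R).
\end{equation}
The first property follows from monotonicity for type (I), and from the decay of $\psi$ for type (II). For the second, $\hat\psi$ has no zeros, $\hat\mu(0)>0$, and for $\xi>0$
$$\Re\hat\mu(\pm\xi)=b+\frac1{2\pi\xi}\int_0^\infty\big(|m'(t)|+|m'(-t)|\big)\sin2\pi\xi t\,dt>0,$$
because the sum in brackets decreases strictly as long as it is positive.

\subsection{Sampling inequalities}
For real $g$, Parseval's identity gives the Ron--Shen type formula (compare \cite{BK})
$$\sum_n|\langle f,\pi_{(\lambda_j,\beta(n+\tau j))}g\rangle|^2=\frac1\beta\int_0^{1/\beta}\Big|\sum_kf\big(x+\tfrac k\beta\big)e^{-2\pi i\tau jk}g\big(x+\tfrac k\beta-\lambda_j\big)\Big|^2dx .$$
The upper frame bound in Theorem \ref{gen} follows from \eqref{wiener} and Schur's test.

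For the lower bound, reflect $g$ and rescale so that $\beta=1$ if $\tau=0$, and $\beta=2$ if $\tau=\frac12$. In the second case, separate even and odd $k$. Put
$$F(x)=\sum_kc_kg(x-k),\qquad \tilde F(x)=\sum_k\tilde c_kg(x-k).$$
It is enough to prove the following for each $\eps\in(0,\frac1{10}]$, all real finitely supported $c,\tilde c$, and all sequences $\Lambda=\{\lambda_j\}$ with the indicated gaps:
\begin{align}
\sum_kc_k^2&\lesssim\sum_jF(\lambda_j)^2, &&\eps\le\lambda_{j+1}-\lambda_j\le1-\eps,\label{s1}\\
\sum_k(c_k^2+\tilde c_k^2)&\lesssim\sum_j\big(F(\lambda_j)+(-1)^j\tilde F(\lambda_j+\tfrac12)\big)^2, &&\eps\le\lambda_{j+1}-\lambda_j\le\tfrac12-\eps.\label{s2}
\end{align}

\subsection{Periodization}
Let $T$ be a large even integer. Keep the points of $\Lambda$ in $[1-\frac T2,\frac T2-1]$ and continue them with period $T$. Divide the long gap, whose length is between $2$ and $4$, into $16$ or $17$ equal parts, so that a period contains an even number of points. Continue $c$ and $\tilde c$ with period $T$ as well. By \eqref{wiener}, the sums over one period tend to the original sums in \eqref{s1}, \eqref{s2} as $T\to\infty$.

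So it suffices to prove \eqref{s1} and \eqref{s2} for such periodic data, with constants independent of $T$. In Section \ref{pos} the data are periodic, and sums of periodic sequences are taken over one period. Considering the Fourier coefficients of $F$ with frequencies in $[0,1)$, we get
\begin{equation}\label{stab}
\int_0^TF^2\ge\min_{[0,1]}|\hat g|^2\sum_kc_k^2 .
\end{equation}

\subsection{The critical density}
Let $\Gamma$ be as in \eqref{shear} with $\alpha\beta=1$. After a dilation, $\alpha=\beta=1$. Multiplication by $e^{-\pi i\tau t^2}$ turns $\gG(g;\Gamma)$ into $\gG(e^{-\pi i\tau t^2}g;\Z^2)$, up to unimodular factors. By the Zak transform criterion \cite[Ch.~8]{Gro}, this system is a frame if and only if
\begin{equation}\label{zak}
\sum_ke^{-\pi i\tau k^2}g(x+k)z^k,\qquad 0<x<1,\ |z|=1,
\end{equation}
is essentially bounded and essentially bounded away from zero.

\section{Frame property for symmetric lattices}\label{pos}

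\subsection{Signed area}
For $a,b\in\R^2$ put $[a,b]=a_1b_2-a_2b_1$ and $a^\perp=(-a_2,a_1)$. We shall use the identity
\begin{equation}\label{id}
[a,c]\,b=[b,c]\,a+[a,b]\,c .
\end{equation}
Let $H_j\in\R^2$ and $u_j\in\R$ be periodic sequences with $[H_j,H_{j+1}]\neq0$. Consider the lines $\langle p,H_j\rangle=u_j$, and let $p_j$ be the intersection of the lines with numbers $j$ and $j+1$. Twice the signed area of the resulting closed polygon is
\begin{equation}\label{area}
S=\sum_j[p_{j-1},p_j]=\sum_j\left(\frac{2u_ju_{j+1}}{[H_j,H_{j+1}]}-\frac{[H_{j-1},H_{j+1}]\,u_j^2}{[H_{j-1},H_j][H_j,H_{j+1}]}\right).
\end{equation}
To see the second equality, write $p_j-p_{j-1}=s_jH_j^\perp$. Then $[p_{j-1},p_j]=s_ju_j$, and $s_j$ is found by taking the scalar product with $H_{j+1}$ and using \eqref{id}.

Take three lines with normals $a,b,c$, where $[a,b]$, $[b,c]$ and $[a,c]$ are positive. Let $p_{ab},p_{bc},p_{ac}$ be their intersections, let the second line be $\langle p,b\rangle=u$, and put $\delta=u-\langle p_{ac},b\rangle$. Then $p_{ab}=p_{ac}+\delta a^\perp/[a,b]$ and $p_{bc}=p_{ac}-\delta c^\perp/[b,c]$. Hence
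\begin{equation}\label{tri}
[p_{ab},p_{bc}]+[p_{bc},p_{ac}]+[p_{ac},p_{ab}]=-\frac{[a,c]}{[a,b][b,c]}\,\delta^2\le0 .
\end{equation}
For collinear points, $[p,p'']=[p,p']+[p',p'']$. So inserting the second line between two consecutive sides with normals $a$ and $c$ changes $S$ by exactly \eqref{tri}. In particular, \emph{insertion does not increase $S$}.

For an admissible window $g=\psi*\mu$ define
$$\sigma(x)=(-1)^{\lfloor x\rfloor},\qquad E(x)=\sum_k(-1)^kg(x+k),\qquad H=(E,\psi*\sigma),$$
and $d(x,y)=[H(x),H(y)]$. The curve $H$ is bounded and $H(x+1)=-H(x)$, so $d(x,y)=d(y,x+1)$. For type (II) the curve is continuous.

A \emph{mesh} is a $T$-periodic discrete set $X=\{x_j\}$ whose gaps are all less than $1$. We write $S_X(F)$ for \eqref{area} with $H_j=H(x_j)$ and $u_j=F(x_j)$.

\begin{lemma}\label{key}
Let $g$ be admissible.
\begin{enumerate}
\item[(a)] For every $\eps>0$ we have $d(x,y)\gtrsim1$ when $\eps\le y-x\le1-\eps$.
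\item[(b)] If $x<y<z<x+1$, then $d(x,z)\le d(x,y)+d(y,z)$. Equality implies that $H([x,z])$ lies on a line.
\item[(c)] $S_X(F)\ge0$ for every mesh $X$ and every real $T$-periodic sequence $c$.
\end{enumerate}
\end{lemma}

The proof of the lemma begins in Section \ref{pl}. We first derive the theorems from it.

\subsection{Proof of Theorem \ref{gen}. Step 1}
We prove \eqref{s1}. For $0<\theta<1$ insert the points $t_j=\lambda_j+\theta(\lambda_{j+1}-\lambda_j)$ into $\Lambda$. Let $p_j$ be the vertices of the polygon for $\Lambda$. By Lemma \ref{key}(a),(c) and \eqref{tri},
$$\sum_j\big(F(t_j)-\langle p_j,H(t_j)\rangle\big)^2\lesssim S_\Lambda(F)-S_{\Lambda\cup\{t_j\}}(F)\le S_\Lambda(F)\le\sum_j|p_j|^2 .$$
By (a), $|p_j|\lesssim|F(\lambda_j)|+|F(\lambda_{j+1})|$. Therefore $\sum F(t_j)^2\lesssim\sum F(\lambda_j)^2$, uniformly in $\theta$. Integrating in $\theta$ and applying \eqref{stab}, we obtain \eqref{s1}.

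\subsection{Step 2}
We turn to \eqref{s2}. Put $u_j=F(\lambda_j)$ and $\rho_j=u_j+(-1)^j\tilde F(\lambda_j+\frac12)$. By (c),
$$S_\Lambda(F)+S_{\Lambda+1/2}(\tilde F)\ge0 .$$
Let $-Q(u)$ be the value of this sum when each $\tilde F(\lambda_j+\frac12)$ is replaced by $-(-1)^ju_j$. The coefficients in \eqref{area} are bounded, so
$$Q(u)\lesssim\|\rho\|(\|u\|+\|\rho\|).$$
We shall prove that
\begin{equation}\label{Q}
Q(u)\gtrsim\|u\|^2 .
\end{equation}
This gives $\|u\|\lesssim\|\rho\|$, and then the same bound for the values $\tilde F(\lambda_j+\frac12)$. Applying \eqref{s1} to $F$ and to $\tilde F$, we get \eqref{s2}.

We split $Q$ into contributions of the cells $[\lambda_j,\lambda_{j+1}]$. For consecutive points $x<y<z$ of either mesh, \eqref{id} gives
$$\frac{d(x,z)}{d(x,y)d(y,z)}=\frac1{d(y,y+\frac12)}\left(\frac{d(x,y+\frac12)}{d(x,y)}+\frac{d(z,y+\frac12)}{d(y,z)}\right).$$
Assign the first term to the cell $[x,y]$ and the second to $[y,z]$. For a cell $[s,t]=[\lambda_j,\lambda_{j+1}]$ put
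$$P=d(s,t),\quad R=d(t,s+\tfrac12),\quad P'=d(s+\tfrac12,t+\tfrac12),\quad R'=d(t+\tfrac12,s+1).$$
All four numbers are $\asymp1$ by (a). We obtain $Q=\sum q_j$, where $q_j=Au_j^2-2Cu_ju_{j+1}+Bu_{j+1}^2$ and
$$A=\frac{R/P+R'/P'}{d(s,s+\frac12)},\qquad B=\frac{R'/P+R/P'}{d(t,t+\frac12)},\qquad C=\frac1P-\frac1{P'} .$$
By \eqref{id}, $d(s,s+\frac12)\,d(t,t+\frac12)=PP'+RR'$. Expanding, we find
\begin{equation}\label{det}
AB-C^2=\frac{(R+R')^2-(P-P')^2}{PP'(PP'+RR')} .
\end{equation}
Since $P=d(t,s+1)$, two applications of (b) give $P\le R+P'+R'$. Likewise $P'\le R'+P+R$. Thus
$$\omega_j:=R+R'-|P-P'|\ge0 ,$$
and $q_j\ge(\sqrt A|u_j|-\sqrt B|u_{j+1}|)^2$. As $A,B\asymp1$, it follows that
\begin{equation}\label{chain}
u_j^2\lesssim q_j+u_{j+1}^2 .
\end{equation}

\subsection{Step 3}
Fix an integer $L>1/(2\eps)$. We claim that among any $L$ consecutive cells there is one with $\omega_j\gtrsim1$. For that cell $u_j^2\lesssim q_j$ by \eqref{det}. At most $L$ iterations of \eqref{chain} then bound every $u_j^2$, and \eqref{Q} follows.

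The total length of the $L$ cells is less than $(L-1)/2$. So, for every $x_*$,
\begin{equation}\label{miss}
\text{one of the $L$ intervals $(s,t]$ contains no point of $x_*+\tfrac12\Z$.}
\end{equation}

Let $g$ be of type (I), and take the cell given by \eqref{miss} with $x_*=0$. A shift by $\frac12$ does not change $\omega_j$, so we may assume $0\le s<t<\frac12$. On $[0,1)$ we have $H=(E,1)$ and $d(x,y)=E(x)-E(y)$. Hence $R'=d(s,t+\frac12)=P+R+P'$, and $\omega_j\ge2R\gtrsim1$.

Let $g$ be of type (II). By continuity and compactness it suffices to exclude that $\omega_j=0$ for all $L$ cells. In that case, by (b), for each cell $H$ maps one of the intervals $[t,s+1]$, $[t+\frac12,s+\frac32]$ into a line. These intervals are longer than $\frac12$.

Extend the first of them to a maximal closed interval $I$ which is mapped into the same line. By (a) this line misses the origin. Since $H(x+1)=-H(x)$, we get $|I|<1$. Each of the other intervals has an integer translate which overlaps $I$ in a segment. By (a), $H$ is not constant on that segment, so the two lines coincide and the translate lies in $I$.

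Choose $x_*\notin I+\Z$. Then each of the $L$ intervals $(s,t)$ meets $x_*+\frac12\Z$, contrary to \eqref{miss}. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cont}}\label{pm}
In both statements the case $D(\Gamma)>1$ is contained in Theorem \ref{gen}, and there are no frames with $D(\Gamma)<1$. Let $D(\Gamma)=1$.

If $g$ is continuous and admissible, the Zak transform of $e^{-\pi i\tau t^2}g$ is continuous by \eqref{wiener}. It therefore has a zero \cite[Ch.~8]{Gro}. This proves Corollary \ref{cont}.

For the window \eqref{phi} put $r_k=e^{-w_k}$ and
$$\Phi(z)=\sum_{k=1}^N\frac{a_kr_k^x}{1-r_kz},\qquad 0\le x\le1,\ |z|=1.$$
If $\tau=0$, then \eqref{zak} equals $\Phi(z)$, and $\Re\Phi>0$. If $\tau=\frac12$, it equals $\frac{1-i}2\big(\Phi(z)+i\Phi(-z)\big)$. For $r,r'\in(0,1)$,
$$\Re\big((1-rz)(1+r'\bar z)\big)\ge1-rr'-|r-r'|>0 .$$
Hence $\Re\big(\Phi(z)\overline{\Phi(-z)}\big)>0$, and so $\Phi(z)\ne-i\Phi(-z)$. In both cases \eqref{zak} extends to a continuous function without zeros on a compact set. Theorem \ref{main} follows. \qed

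\smallskip
For comparison, let $g(t)=r^t\chi_{[0,3)}(t)$ with $r=\frac{\sqrt5-1}2$. This decreasing window generates a frame over $\Z^2$. For $\tau=\frac12$, however, \eqref{zak} equals $r^x(1-irz+r^2z^2)$, which vanishes at $z=-i$.

\subsection{Proof of Lemma \ref{key}. Preliminaries}\label{pl}
Call a $2$-periodic function \emph{simple} if it does not have strictly alternating signs at any four points $t_1<t_2<t_3<t_4<t_1+2$. Along with (a) and (c) we shall prove the following.
\begin{enumerate}
\item[(d)] For all $v\in\R^2$ and $h\in\R$ the function $\langle v,H\rangle-h$ is simple.
\end{enumerate}

Statements (a) and (d) imply (b). Indeed, choose $v$ so that $G=\langle v,H\rangle$ equals $1$ at $x$ and at $z$. By \eqref{id}, $G(y)=(d(x,y)+d(y,z))/d(x,z)$. Since $G(x+1)=-1$, (d) gives $G\ge1$ on $[x,z]$, which is the inequality in (b).

Suppose that $G(y)=1$, and let $x<y'<y$. By \eqref{id}, $d(y',z)=d(y,z)G(y')+d(y',y)$. The inequality just proved forces $G(y')\le1$, so $G(y')=1$. The case $y<y'<z$ is the same.

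We first treat type (I), and then add the factors of $\psi$ one at a time.

\subsection{Step 1. Windows of type (I)}
Fix $z$ with $|z|=1$ and put $Z(x)=\sum_km(x+k)z^k$. For $0<x<1$ and $k\geq0$ let $f_k^+=-m'(x+k)$ and $f_k^-=m'(x-1-k)$. Each of the sequences $f=f^\pm$ is non-negative, non-increasing and convex, and $\sum kf_k<\infty$.

Put $e_n=\sum_{i\ge0}(-1)^if_{n+i}$ and $b_n=e_n-e_{n+1}$. Then $b_n$ is a sum of second differences of $f$, so $b_n\ge0$. Also $f_k=e_k+e_{k+1}$. Thus
$$f=\sum_{n\ge0}b_nf^{(n)},\qquad f^{(n)}=(\underbrace{2,\dots,2}_{n},1,0,0,\dots),\qquad \sum_nb_n=e_0\ge\frac{f_0}2 .$$
Let $W_n(z)=\sum_kf^{(n)}_kz^k$ and $\mathcal D_k(z)=\sum_{|i|\le k}z^i$. Then $W_n(-1)=1$ and
$$|W_n(z)|^2+1=2\sum_kf_k^{(n)}\mathcal D_k(z),$$
since on both sides the coefficient of $z^i$ is $4(n-|i|)+2$ for $|i|\le n$. With $b_n^\pm$ corresponding to $f^\pm$, we have
$$-Z'(x)=\sum_nb_n^+W_n(z)-\bar z\sum_nb_n^-W_n(\bar z).$$
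Taking $z=-1$ gives
\begin{equation}\label{Ep}
-E'(x)=\sum_n(b_n^++b_n^-)\ge\tfrac12\big(|m'(x)|+|m'(x-1)|\big).
\end{equation}
The right-hand side is positive, because the support of $m$ is unbounded. So $E$ decreases strictly on $[0,1)$. Moreover, $d(x,y)=|E(\{x\})-E(\{y\})|$ for $0<y-x<1$, where $\{x\}$ is the fractional part. This gives (a). The function $\langle v,H\rangle$ is monotone on $[0,1)$ and monotone in the opposite direction on $[1,2)$. This gives (d).

By the Cauchy--Schwarz inequality,
$$\frac{|Z'|^2}{|E'|}+|E'|\le\sum_n(b_n^++b_n^-)\big(|W_n(z)|^2+1\big)=2\sum_k(f_k^++f_k^-)\mathcal D_k(z).$$
Integrate over $(0,1)$ and sum by parts. With $\Delta=E(0)-E(1-)$ we obtain
$$\int_0^1\frac{|Z'|^2}{|E'|}+\Delta\le2\Re\big(Z(0)+Z(0-)\big),\quad\text{hence}\quad\int_0^1\frac{|Z'|^2}{|E'|}\le\frac{|Z(0)+Z(0-)|^2}{\Delta}.$$
The function $F$ is a linear combination of the functions $Z$ with $z^T=1$, and $Z(x+k)=z^{-k}Z(x)$. By orthogonality,
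\begin{equation}\label{energy}
\sum_k\int_k^{k+1}\frac{(F')^2}{|E'|}\le\sum_k\frac{(F(k)+F(k-))^2}{\Delta}.
\end{equation}

Now let $X$ be a mesh. Insert the points $k$ and $k-\eta$, $k\in\Z$, with $\eta$ so small that $k-\eta$ and $k$ are neighbours. This does not increase $S$. Changing the sign of a pair $(H_j,u_j)$ does not affect $S$ either. So we may use the normals $(\xi_j,1)$, where $\xi_j=E(\{x_j\})$, and the values $y_j=\sigma(x_j)F(x_j)$. Formula \eqref{area} becomes
$$S=\sum_j\frac{(y_{j+1}-y_j)^2}{\xi_{j+1}-\xi_j}\ge\sum_k\frac{(F(k)+F(k-\eta))^2}{E(0)-E(1-\eta)}-\sum_k\int_k^{k+1}\frac{(F')^2}{|E'|},$$
where the Cauchy--Schwarz inequality was applied on each gap inside $[k,k+1)$. Letting $\eta\to0$ and using \eqref{energy}, we get (c).

\subsection{Step 2. One geometric factor}
Consider periodic data $(H_j,u_j)$ on the grid $\frac1n\Z$, $n\ge2$, such that
\begin{equation}\label{adm}
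H_{j+n}=-H_j,\qquad [H_i,H_j]>0\quad(0<j-i<n).
\end{equation}
Convolve them with a geometric distribution. The result is the periodic solution of
\begin{equation}\label{filter}
(K_j,v_j)=r(K_{j-1},v_{j-1})+(1-r)(H_j,u_j),\qquad0<r<1 .
\end{equation}
We claim that this operation preserves \eqref{adm}, does not decrease $S$, and maps simple sequences to simple ones.

Condition \eqref{adm} means that the $H_j$ have strictly increasing arguments $\theta_j$ with $\theta_{j+n}=\theta_j+\pi$. The vector
$$K_j=\frac{1-r}{1+r^n}\sum_{i=0}^{n-1}r^iH_{j-i}$$
has an argument $\theta_j'\in(\theta_{j+1}-\pi,\theta_j)$. By \eqref{filter}, $\theta_j'<\theta'_{j+1}<\theta_{j+1}$. Also $\theta'_{j+n}=\theta'_j+\pi$. So $K$ satisfies \eqref{adm}, and the brackets $[K_j,H_j]$, $[K_j,H_{j+1}]$ are positive.

Let $p'_j$ be the intersection of the new lines $j-1$ and $j$. By \eqref{filter} it lies on the old line $j$, as do $p_{j-1}$ and $p_j$. Therefore
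$$S_{\rm old}-S_{\rm new}=\sum_j\big([p'_j,p_j]+[p_j,p'_{j+1}]+[p'_{j+1},p'_j]\big).$$
Each term is non-positive by \eqref{tri} with $(a,b,c)=(K_j,H_j,H_{j+1})$.

Finally, at the first index of a run of positive (negative) values of $v$, the value of $u$ is positive (negative). So $v$ is simple whenever $u$ is. This is the classical cyclic variation diminishing property; see \cite{MSW}.

Reversing the index and reflecting the plane preserves \eqref{adm} and \eqref{area}. Hence the claim also holds for geometric distributions on the negative semi-axis.

\subsection{Step 3. Passage to the limit}
Let $\psi\in\mathcal P$ have a density. Truncate the product in \eqref{pf} and replace $e^{-\kappa\xi^2}$ by $(1+\kappa\xi^2/l)^{-l}$. Then replace each exponential distribution by a geometric one. A diagonal argument shows that $\psi$ is the weak limit of measures $\psi_n$ on $\frac1n\Z$, each a translate of a finite convolution of geometric distributions.

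If $G$ is bounded and continuous off $\Z$, and $x_n\to x$, then $(\psi_n*G)(x_n)\to(\psi*G)(x)$. In particular, $\psi*G$ is simple whenever such a $G$ is simple.

Let $m$ be of type (I). By Steps 1 and 2, the data for $\psi_n*m$ satisfy \eqref{adm} and (d) on $\frac1n\Z$. They have $S\ge0$ on the whole grid, and hence on every mesh contained in it. Approximating points by grid points, we conclude that $g=\psi*m$ has the following properties:
\begin{equation}\label{weak}
\text{(d) holds, and }\ d(x,y)\ge0\ \text{ for }0<y-x<1 .
\end{equation}

For a general window of type (II), approximate $\mu$ by the windows of type (I)
$$m_n(t)=bne^{nt}\chi_{(-\infty,0)}(t)+m\big(t+\tfrac1n\operatorname{sign}t\big)+\tfrac1ne^{-|t|}.$$
The sum of the last two terms tends to $m$ in $L^1$. If $b>0$, the density of $\psi$ is continuous, since $g$ and $\psi*m$ are. So the functions $F$ and $H$ built from $\psi*m_n$ converge pointwise to those built from $g$. Thus \eqref{weak} holds for every window of type (II).

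In Step 4 we deduce from \eqref{weak} that $d(x,y)>0$ for $0<y-x<1$. This gives (a) by compactness. It also shows that the denominators in \eqref{area} have non-zero limits in both passages above, so that (c) survives both of them.

\subsection{Step 4. Strict positivity}
Suppose that $d(x,y)=0$ with $0<y-x<1$. Then $G=\langle v,H\rangle$ vanishes at $x$ and $y$ for some $v\neq0$.

First, $G\not\equiv0$. Otherwise, as $\hat\psi$ has no zeros, the measure $\sum(-1)^k\mu(\cdot+k)$ would be a multiple of $\sigma$. Then $b=0$, and $m'=0$ on $(-1,0)\cup(0,1)$ by \eqref{Ep}, whose proof applies to every $\mu\in\mathcal M$. This would give $\mu=0$.

So, changing the sign of $v$ if necessary, we can choose $s$ with $G(s)<0<G(s+1)$. The interval $(s,s+1)$ contains two zeros of $G$. Let $J$ be the segment between them. By (d), $G=0$ on $J$, since otherwise $G-h$ would have four alternating signs on $[s,s+1]$ for some small $h$.

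For small $\eta$, the values of $G\pm\eta\,\psi*\sigma$ on $J$ lie strictly between its values at $s$ and $s+1$. By (d) again, both functions are non-decreasing on $J$. Hence $\psi*\sigma$ is constant on $J$.

If $\kappa>0$ in \eqref{pf}, this is impossible, since $\psi*\sigma$ is real-analytic and non-constant. If $\kappa=0$, write $\psi=\psi_1*\psi_2$, where $\psi_1\in\mathcal P$ and $\psi_2$ is a one-sided exponential density. The function $E_2=\sum(-1)^k\psi_2(\cdot+k)$ is simple and bounded away from zero. So for a small $\eta>0$ and every integer $l$, the function $E_2(t)+\eta\sin\pi lt$ is simple, and so is its convolution with $\psi_1$.

But $\psi_1*E_2=\frac12(\psi*\sigma)'$ vanishes inside $J$. There the convolution is a non-zero sinusoid of period $2/l$, which is a contradiction for large $l$. \qed

\section{Counterexamples}\label{cex}

\subsection{Proof of Theorem \ref{neg}(i)}
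The lattice has the form \eqref{shear} with $2\tau\notin\Z$, and we may assume $\alpha=\beta=1$. For the window $e^{-wt}\chi_{[0,\infty)}$, the function \eqref{zak} equals $e^{-wx}\Theta(e^{-w}z)$, where
$$\Theta(\zeta)=\sum_{k\ge0}\theta_k\zeta^k,\qquad\theta_k=e^{-\pi i\tau k^2}.$$
As $\Theta(0)=1$, it suffices to find a zero of $\Theta$ in the open unit disc.

Choose $n\ge3$ with $\tau n\in2\Z$. Then $(1-\zeta^n)\Theta(\zeta)=\sum_{k<n}\theta_k\zeta^k$. The product of the roots of this polynomial has modulus one. If no root lies in the open disc, then all of them lie on the circle. In that case the sequence $(\overline{\theta_{n-1-k}})_{0\le k<n}$ is proportional to $(\theta_k)_{0\le k<n}$.

The ratio $\theta_{k-1}\theta_{k+1}/\theta_k^2$ equals $e^{-2\pi i\tau}$. For the reversed conjugate sequence the same ratio equals $e^{2\pi i\tau}$. Hence $2\tau\in\Z$, a contradiction. \qed

\subsection{Proof of Theorem \ref{neg}(ii). Step 1}
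We shall violate the lower frame bound, so we may enlarge $\Gamma$. Passing to a lattice which contains it with finite index, we may assume that $D(\Gamma)=q$ is an integer. The hypothesis about the axis is preserved. Let $\Gamma_0\subset\Gamma$ be a sublattice of index $q$, with coset representatives $\g@mma$-free notation $\gamma_1,\dots,\gamma_q$.

Since $D(\Gamma_0)=1$, the Zak transform composed with a metaplectic operator \cite[Chs.~8, 9]{Gro} is a unitary map $\mathcal Z:L^2(\R)\to L^2(\T^2)$ with two properties.
\begin{itemize}
\item The operators $\pi_\gamma$, $\gamma\in\Gamma_0$, become multiplications by the characters of $\T^2$, up to unimodular constants. Each character occurs once.
\item Every $\pi_\zeta$, $\zeta\in\R^2$, becomes a weighted translation $U_\zeta F=u_\zeta F(\cdot+t_\zeta)$ with $|u_\zeta|=1$.
\end{itemize}
Put $X[h]=(\mathcal Z\pi_{\gamma_j}h)_{j=1}^q$, a function on $\T^2$ with values in $\mathbb C^q$. By Parseval's identity,
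$$\sum_{\gamma\in\Gamma}|\langle f,\pi_\gamma h\rangle|^2=\int_{\T^2}|\mathcal Zf|^2\,|X[h]|^2 .$$
So we need a window \eqref{phi} with $\operatorname{ess\,inf}|X[\phi]|=0$.

\subsection{Step 2}
Let $h_w(t)=\sqrt{2w}\,e^{-wt}\chi_{[0,\infty)}(t)$. Then $\|h_w\|=1$ and
\begin{equation}\label{amb}
|\langle h_w,\pi_{(x,y)}h_w\rangle|^2=\frac{e^{-2w|x|}}{1+(\pi y/w)^2}.
\end{equation}
Suppose that $\Gamma$ has no non-zero point with $x=0$. There are $w_n\to\infty$ for which the lattice $\{(w_nx,y/w_n):(x,y)\in\Gamma_0\}$ has no non-zero vector shorter than $1$. Indeed, a lattice of covolume one has at most one primitive vector shorter than $1$, up to sign. If such a vector existed for all large $w$, by continuity it would come from a fixed point $(x,y)\in\Gamma_0$. This would force $x=0$.

Put $\zeta_0=(0,1)$. Using \eqref{amb}, we see that along this sequence:
\begin{enumerate}
\item $h_{w_n}\to0$ weakly, and $\|\pi_{\zeta_0}h_{w_n}-h_{w_n}\|\to0$;
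\item $\langle h_{w_n},\pi_\gamma h_{w_n}\rangle\to0$ for each $\gamma\in\Gamma\setminus\{0\}$;
\item $\sup_n\sum_{\gamma\in\Gamma_0}|\langle h_{w_n},\pi_\gamma h_{w_n}\rangle|^2<\infty$.
\end{enumerate}
If instead $\Gamma$ has no non-zero point with $y=0$, the same argument gives (1)--(3) with $w_n\to0$ and $\zeta_0=(1,0)$.

\subsection{Step 3}
Write $X_n=X[h_{w_n}]=(X_{n,j})_j$. The sum in (3) equals $\|X_{n,j}\|_4^4$, so the $X_n$ are bounded in $L^4$. We claim that, weakly in $L^2(\T^2)$,
\begin{equation}\label{moments}
X_{n,j}\overline{X_{n,l}}\to\delta_{jl},\qquad X_{n,j}X_{n,l}\to0 .
\end{equation}
The first relation follows from (2), which gives the convergence of each Fourier coefficient.

For the second, consider the unitary operators $V_\zeta F=u_\zeta^2F(\cdot+t_\zeta)$. They satisfy $V_\zeta(FG)=U_\zeta F\cdot U_\zeta G$. We have $\pi_{\zeta_0}\pi_\zeta=e(\zeta)\pi_\zeta\pi_{\zeta_0}$, where $e(\zeta)$ takes all unimodular values. Consequently $V_{\zeta_0}V_\zeta=e(\zeta)^2V_\zeta V_{\zeta_0}$.

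By (1), $U_{\zeta_0}X_{n,j}-e(\gamma_j)X_{n,j}\to0$ in $L^2$. So any weak limit point $M$ of $X_{n,j}X_{n,l}$ satisfies $V_{\zeta_0}M=e(\gamma_j)e(\gamma_l)M$. If $M\ne0$, the functions $V_\zeta M$ are eigenvectors of $V_{\zeta_0}$ with uncountably many different eigenvalues. This is impossible in a separable Hilbert space, and \eqref{moments} is proved.

\subsection{Step 4}
We show that, for some $N$, the convex hull of $X_1(p),\dots,X_N(p)$ contains the origin for a set of $p\in\T^2$ of positive measure.

Suppose not. By separation and compactness, for almost every $p$ there is a unit vector $v(p)\in\mathbb C^q$ such that
$$Y_n(p):=\Re\langle X_n(p),v(p)\rangle\ge0\qquad\text{for all }n.$$
Such vectors form a compact set, and taking the lexicographically first one makes $v$ measurable. By (1), $\|Y_n\|_1=\int Y_n\to0$. Since the $Y_n$ are bounded in $L^4$, also $\|Y_n\|_2\to0$. On the other hand, by \eqref{moments},
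$$2\|Y_n\|_2^2=\int|\langle X_n,v\rangle|^2+\Re\int\langle X_n,v\rangle^2\longrightarrow\int|v|^2=1 ,$$
a contradiction.

For almost every $p$, the value $(X_1(p),\dots,X_N(p))$ belongs to the essential range of $(X_1,\dots,X_N)$. So we can choose such a point $p$ and numbers $a_n\ge0$, with sum one, for which $\sum a_nX_n(p)=0$. After the zero terms are omitted, $\phi=\sum a_nh_{w_n}$ has the form \eqref{phi}, and $\operatorname{ess\,inf}|X[\phi]|=0$. \qed

\end{document}
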